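\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Cstar}{\CC^\times}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\fun}{\mathbf{1}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

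\title[Quantum Cohomology of Weighted Complete Intersections]{The Full Quantum Orbifold Cohomology of Weighted Projective Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Coates, Corti, Lee and Tseng found the small quantum orbifold cohomology of weighted projective space. We extend their theorem to all quasismooth weighted projective complete intersections, to all orbifold cohomology classes, and to big quantum cohomology. No positivity or convexity is assumed, and any number of primitive classes may be inserted. The big $J$-function is obtained from an $I$-function which, to each order in the insertions and outside finitely many degrees, is a hypergeometric series weighted by the equivariant class of a variety of interpolation data. At the origin of this family we describe the whole quantum ring by intersection numbers on spaces of polynomials, and evaluate them apart from finitely many terms of small degree. For terminal Fano and Calabi--Yau complete intersections this is the small quantum ring. Three primitive classes can have a non-zero Gromov--Witten invariant of positive degree.
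\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

In this paper we determine the genus-zero Gromov--Witten theory of a quasismooth complete intersection $\cX$ in weighted projective space, in terms of intersection theory on spaces of polynomials in one variable. When there are no equations, the small quantum ring and the small $J$-function are given by Theorems~1.1 and~1.7 of Coates--Corti--Lee--Tseng \cite{CCLT}. Once there are equations, each sector of the inertia stack can carry primitive classes. These are hard to reach because a polynomial loop takes its values in the affine cone over $\cX$, and a primitive class does not extend to a cohomology class on the cone. It does extend as a cycle, however, and evaluation of polynomial loops is a quasi-smooth morphism, along which cycles can be pulled back. When marked points collide we replace the product of cones by a variety of interpolation data. Localization on graph spaces then shows that the resulting theory is the Gromov--Witten theory of $\cX$ in different co-ordinates.

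To state the results, fix positive integers $w_0,\dots,w_n$ and weighted homogeneous polynomials $G_1,\dots,G_c$ of positive degrees $d_1,\dots,d_c$, where $0\le c<n$. Let $Y\subset\CC^{n+1}$ be their zero locus. We assume only that $dG$ has rank $c$ on $Y-\{0\}$, and set
\[
\cX=\big[(Y-\{0\})/\Cstar\big]\subset\PP(w_0,\dots,w_n).
\]
For $f\in\QQ$, let $V^f\subset\CC^{n+1}$ be spanned by the co-ordinate axes with $fw_i\in\ZZ$. Put $Y^f=Y\cap V^f$ and $\cX^f=\cX\cap\PP(V^f)$, and let $X^f$ be the coarse moduli space of $\cX^f$. The orbifold cohomology of $\cX$ is
\[
H=\bigoplus_{f\in F}H^\bullet(\cX^f;\CC),\qquad F=\{f\in[0,1)\cap\QQ\mid\cX^f\neq\varnothing\}.
\]
Let $P=c_1(\cO(1))$, and let $\fun_f$ be the unit of $H^\bullet(\cX^f)$, which is zero if $\cX^f$ is empty. Combinations of the classes $P^h\fun_f$, $0\le h\le\dim\cX^f$, are called \emph{ambient}. Classes orthogonal to all of these are called \emph{primitive}, and $H$ is the direct sum of the two subspaces. Degrees $d$ are non-negative multiples of $1/\mathrm{lcm}(w_0,\dots,w_n)$, the Novikov ring is $\Lambda=\CC[\![Q^{1/\mathrm{lcm}(w_0,\dots,w_n)}]\!]$, and $\bullet_\tau$ is the quantum product at $\tau$. We write $\langle\ell\rangle$ for the fractional part of $\ell$, and
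\[
\Pi_w(a,\ell)=\prod_{k\in\ZZ\colon a\le k<\ell w}\big(wP+(\ell w-k)z\big).
\]
If $\ell w<a$ then $1/\Pi_w(a,\ell)$ means the product of the same factors over $\ell w\le k<a$.

\subsection*{The Quantum Ring}

Define an endomorphism $\bI_0(z)$ of $H$ by $\bI_0(\alpha)=\alpha$ for primitive $\alpha$, and
\begin{equation}
\label{eq:I0}
\bI_0(P^h\fun_f)=\sum_{d\ge0}Q^d(P+dz)^h\,
\frac{\prod_j\Pi_{d_j}(fd_j,f+d)}{\prod_i\Pi_{w_i}(fw_i,f+d)}\,\fun_{\langle f+d\rangle}.
\end{equation}
Order by order in $Q$ there is a unique \emph{Birkhoff factorization} $\bI_0=L_0K_0$ with $L_0=\mathrm{id}+O(z^{-1})$ and $K_0$ polynomial in $z$. Let $\kappa=K_0|_{z=0}$, and let $\tau_0$ be the coefficient of $z^{-1}$ in $L_0(\fun_0)$. Note that $\kappa$ fixes the primitive classes.

Next we define a trilinear form on $H$. Let $\alpha_a\in H^\bullet(\cX^{f_a})$ for $a=1,2,3$, suppose that $\ell=d+f_1+f_2+f_3$ is an integer, and fix distinct $t_1,t_2,t_3\in\CC$. Consider non-zero vectors of polynomials $x(t)$ such that $G(x)=0$, $\deg x_i\le\ell w_i$, and $x_i$ vanishes to order at least $f_aw_i$ at $t_a$. Modulo $\Cstar$ they form a closed substack $M_d$ of a weighted projective space. The coefficients of $(t-t_a)^{f_aw_i}$ form a vector in $V^{f_a}$, the \emph{leading coefficient} of $x$ at $t_a$. This gives a map
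\[
\rho\colon M_d\longrightarrow\big[Y^{f_1}\times Y^{f_2}\times Y^{f_3}/\Cstar\big],
\]
which has a virtual pull-back $\rho^!$ (see Section~\ref{sec:diagram}). Let $\Gamma^f\subset Y^f\times X^f$ be the closure of the graph of $Y^f-\{0\}\to X^f$, and put
\[
C_d(\alpha_1,\alpha_2,\alpha_3)=\int_{\rho^![\Gamma^{f_1}\times\Gamma^{f_2}\times\Gamma^{f_3}]}\alpha_1\times\alpha_2\times\alpha_3 .
\]
Set $C_d=0$ if $\ell\notin\ZZ$, and $C=\sum_dQ^dC_d$.

\begin{thm}[see Section~\ref{sec:ring}]
\label{thm:ring}
There is a unique product $*$ on $H\otimes\Lambda$ such that
\[
C(\alpha*\beta,\gamma,\fun_0)=C(\alpha,\beta,\gamma).
\]
The map $\alpha\mapsto\kappa(\alpha*\kappa^{-1}\fun_0)$ is an isomorphism from $(H\otimes\Lambda,*)$ to the quantum orbifold cohomology algebra $(H\otimes\Lambda,\bullet_{\tau_0})$. Furthermore:
\begin{enumerate}
\item Let $\alpha_a=P^{h_a}\fun_{f_a}$ and $\ell\in\ZZ$. Put $e(w)=\ell w-\sum_a\lceil f_aw\rceil$ and
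\[
b=\#\{i\mid e(w_i)=-2\}-\#\{j\mid e(d_j)=-2\}.
\]
Then $C_d(\alpha_1,\alpha_2,\alpha_3)$ vanishes unless
\[
h_1+h_2+h_3=\sum_i(e(w_i)+1)-\sum_j(e(d_j)+1)-1,
\]
and in that case it is the coefficient of $y^b$ in
\[
\frac{\prod_{j\colon e(d_j)\ge0}d_j^{\,e(d_j)+1}}{\prod_{i\colon e(w_i)\ge0}w_i^{\,e(w_i)+1}}\cdot
\frac{\prod_{i\colon e(w_i)=-2}(1+w_iy)}{\prod_{j\colon e(d_j)=-2}(1+d_jy)} .
\]
\item If some $\alpha_a$ is primitive then $C_d(\alpha_1,\alpha_2,\alpha_3)=0$ for $d>1/\min_jd_j$.
\item $C_0$ is the triple intersection form of the Chen--Ruan product.
\end{enumerate}
\end{thm}

Let $k_\cX=\sum_jd_j-\sum_iw_i$ and $k_f=\sum_j\lceil fd_j\rceil-\sum_i\lceil fw_i\rceil$.

\begin{cor}
\label{cor:small}
Suppose that $k_\cX\le0$ and that $k_f<-1$ for all non-zero $f\in F$. Then $\tau_0\in\Lambda\fun_0+\Lambda P$, so Theorem~\ref{thm:ring} gives the whole small quantum orbifold cohomology ring of $\cX$. If moreover $k_\cX<0$, then
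\[
\sum_dQ^d\langle\kappa\alpha_1,\kappa\alpha_2,\kappa\alpha_3\rangle^\cX_{0,3,d}=C(\alpha_1,\alpha_2,\alpha_3).
\]
\end{cor}

These are the hypotheses of \cite[Corollary~1.9]{CCLT}. By \cite[Proposition~1.10]{CCLT} they hold when $\cX$ is well-formed and terminal with $k_\cX\le0$. In Section~\ref{sec:examples} we recover \cite[Theorem~1.1]{CCLT} as the case $c=0$. We also give terminal Fano hypersurfaces of degree $d_1$ on which three primitive classes have a non-zero invariant of degree $1/d_1$, so the bound in~(2) is sharp.

\subsection*{The Big $J$-Function}

Let $\ff=(f_1,\dots,f_m)\in F^m$. Points $t_1,\dots,t_m\in\CC$, not necessarily distinct, define divisors
\begin{equation}
\label{eq:divisors}
D(w)=\sum_a\lceil f_aw\rceil\,[t_a],\qquad D^+(w)=\sum_a(\lfloor f_aw\rfloor+1)\,[t_a],
\end{equation}
whose degrees we call $\nu(w)$ and $\nu^+(w)$. Let $\bA_\ff$ be the affine space of all
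\[
(t_1,\dots,t_m;x_0,\dots,x_n),\qquad x_i\in\cO(-D(w_i))/\cO(-D^+(w_i)).
\]
If the $t_a$ are distinct then $x$ is just a choice of leading coefficient at each $t_a$. Put $X^\ff=\prod_aX^{f_a}$. The \emph{interpolation variety} $\Gamma_\ff\subset\bA_\ff\times X^\ff$ is the closure of the set of $(t;x;\xi)$ such that the $t_a$ are distinct and the leading coefficient at each $t_a$ is a point of $Y^{f_a}-\{0\}$ lying over $\xi_a$.

A two-dimensional torus acts on $\Gamma_\ff$, by scaling and by rotation of the line. The co-ordinate $t_a$ has weight $z$, and the coefficient of $t^k$ in $x_i$ has weight $w_i\lambda-kz$. For $\alpha=\alpha_1\times\dots\times\alpha_m\in H^\bullet(X^\ff)$, let
\[
R(\alpha;\lambda,z)\in\CC[\lambda,z]
\]
be the equivariant push-forward of $\alpha\cap[\Gamma_\ff]$ to $\bA_\ff$.

Put $\ell=d+\sum_af_a$. Consider tuples $(t_1,\dots,t_m;x)$ in which $x_i$ is a polynomial of degree at most $\ell w_i$ vanishing on $D(w_i)$, $G(x)=0$, and the vector of coefficients of $t^{\ell w_i}$ is non-zero. Let $U_{\ff,d}$ be their quotient by $\Cstar$. The last vector defines $\ev\colon U_{\ff,d}\to\cX^{\langle\ell\rangle}$, and reduction of $x_i$ along $D^+(w_i)$ defines a map $\rho$ which again has a virtual pull-back. Set
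\[
I_d(\alpha)=\ev_\star\big(\alpha\cap\rho^![\Gamma_\ff]\big)\in H[z,z^{-1}],
\]
where $\ev_\star$ is defined by localization with respect to rotation. For $u=\sum_fu_f\in H$ let
\[
I(u,z)=\sum_{m\ge0}\ \sum_{\ff\in F^m}\ \sum_{d\ge0}\frac{Q^d}{m!}\,I_d(u_{f_1}\times\dots\times u_{f_m}).
\]

\begin{thm}[see Section~\ref{sec:J}]
\label{thm:big}
Let $\cX$ be any quasismooth weighted projective complete intersection.
\begin{enumerate}
\item Let $LK$ be the Birkhoff factorization, over $\Lambda[\![u]\!]$, of the endomorphism $\alpha\mapsto z\partial_\alpha I(u,z)$ of $H$. Then the big $J$-function of $\cX$ is given by
\[
\bJ_\cX(\tau(u))=zL(\fun_0),
\]
where $\tau(u)$ is the coefficient of $z^{-1}$ in $L(\fun_0)$. The map $u\mapsto\tau(u)$ is an invertible formal change of variables on the whole of $H$.
\item If $d\cdot d_j>m-1$ for all $j$, then
\[
I_d(\alpha)=\frac{R(\alpha;P+\ell z,z)}{z^m}\,
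\frac{\prod_j\Pi_{d_j}(\nu^+(d_j),\ell)}{\prod_i\Pi_{w_i}(\nu(w_i),\ell)}\,\fun_{\langle\ell\rangle}.
\]
\end{enumerate}
\end{thm}

Thus $I$ determines every genus-zero invariant of $\cX$. In particular, solving $\tau(u)=0$ gives the small quantum ring when the hypotheses of Corollary~\ref{cor:small} fail.

\begin{rem}
For $c=0$, big quantum cohomology is determined by the mirror theorem for toric stacks \cite{CCIT,CCK}. For $c>0$ the results of \cite{CCLT} concern ambient classes. They rest on a quantum Lefschetz principle which can fail in the absence of convexity \cite{CGIJJM}. Mirror theorems without convexity are due to Wang \cite{Wang} and Zhou \cite{Zhou}, and Gu\'er\'e \cite{Guere} treats many non-convex hypersurfaces by another method. The closest earlier work is that of Janda--Sultani--Zhou \cite{JSZ}, who allow ambient insertions and classes of co-ordinate strata. The main new point here is that all classes are allowed.

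In ordinary projective space, small quantum products of primitive classes go back to Beauville \cite{Beauville}, and big quantum cohomology was studied by Hu \cite{Hu}. Arg\"uz--Bousseau--Pandharipande--Zvonkine \cite{ABPZ} give an algorithm in all genera, using large monodromy groups and degeneration to equations of lower degree. Neither tool is available for general weights.
\end{rem}

\begin{rem}
Several ideas are borrowed. The graph space argument is Givental's \cite{Givental:equivariant}, in the form given to it by Ciocan-Fontanine and Kim \cite{CK:wall}. They also built $I$-functions from light marked points \cite{CK:big}; such points carry only classes from the stack quotient, and so no primitive classes (cf.\ \cite{GZZ}). Twisted sectors are encoded by orders of vanishing, as in the extended presentations of \cite{CCIT,Wang,JSZ}. Three-point functions on spaces of polynomials appear in \cite{MP}, and Proposition~\ref{pro:three} is modelled on the adiabatic limit of \cite{Woodward} and the degeneration formula of \cite{Okounkov}. We use Zhou's wall-crossing theorem as an input.
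\end{rem}

\begin{rem}
The polynomials $R$, and the finitely many terms for each $m$ that Theorem~\ref{thm:big}(2) omits, are intersection numbers on explicit spaces of polynomials. We evaluate them for $m\le1$, but have no closed form for general $m$. Likewise the terms of Theorem~\ref{thm:ring} with a primitive insertion and $0<d\le1/\min_jd_j$ are in general left as integrals over $M_d$.
\end{rem}

\section{Orbifold Cohomology, Quantum Cohomology and Quasimaps}
\label{sec:background}

We use the conventions of \cite{AGV} and \cite[Section~2]{CCLT}. Gerbe markings are not trivialized, and $\psi$-classes come from the coarse curve. The Poincar\'e pairing $(\cdot,\cdot)$ is taken on the inertia stack $\coprod_f\cX^f$, and $\{\phi_\epsilon\}$, $\{\phi^\epsilon\}$ are dual bases of $H$. To suppress signs we regard all inserted classes as even elements of $H$ tensored with a Grassmann algebra. Chow groups have rational coefficients. Statements about polynomiality in $z$ refer to the coefficient of each monomial in the formal variables.

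If $fd_j\notin\ZZ$ then $G_j$ vanishes on $V^f$. Taking invariants in the surjection $dG$ shows that the remaining equations cut out $Y^f-\{0\}$ transversely. So for $f\in F$ the cone $Y^f\subset V^f$ is a reduced complete intersection.

\subsection{The $J$-Function}

Set
\[
L_\cX(\tau,z)\gamma=\gamma+\sum_{d,N}\frac{Q^d}{N!}\Big\langle\gamma,\tau,\dots,\tau,\frac{\phi_\epsilon}{z-\psi}\Big\rangle^\cX_{0,N+2,d}\phi^\epsilon ,
\]
summing over $\epsilon$ and omitting unstable terms. The string equation and topological recursion relations give
\begin{equation}
\label{eq:qde}
zL_\cX\fun_0=\bJ_\cX(\tau)=z+\tau+O(z^{-1}),\qquad z\partial_\alpha L_\cX=L_\cX\circ(\alpha\,\bullet_\tau).
\end{equation}
They also imply the Dijkgraaf--Witten relation \cite{Givental:symplectic,Tseng}: if $\tau$ in the definition of $L_\cX$ is replaced by a formal descendant insertion $\mathbf t(\psi)$, the result is $L_\cX(\sigma,z)$ for some $\sigma=\sigma(\mathbf t)$ with values in $H$.

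\subsection{Quasimaps}

Let a torus $T$ act on an affine variety $W$, and let $\theta$ be a character for which stability and semistability agree. A quasimap is a representable map from a twisted curve to $[W/T]$ that sends generic points, nodes and markings to the stable locus. It is $\varepsilon$-stable if $\omega_{\log}\otimes\cL_\theta^{\varepsilon}$ is positive and each base point has length at most $1/\varepsilon$. We need two results.

\begin{thm}[{\cite[Theorem~2.7]{CCK}}]
\label{thm:CCK}
The $\varepsilon$-stable quasimaps of given genus, number of markings and class form a Deligne--Mumford stack, which is proper if $\CC[W]^T=\CC$.
\end{thm}

\begin{thm}[{\cite[Section~1.11]{Zhou}}]
\label{thm:Zhou}
Let $\mathcal F^{0+}$ be the genus-zero descendant potential of quasimaps to $[Y/\Cstar]$ that are $\varepsilon$-stable for all small $\varepsilon$, and let $\mathcal F$ be that of stable maps to $\cX$. There is a series $\mu(\psi)=\sum_{d>0}Q^d\mu_d(\psi)$, with $\mu_d\in H[\psi]$, such that $\mathcal F^{0+}(\mathbf t)=\mathcal F(\mathbf t+\mu)$ modulo terms constant or linear in $\mathbf t\in H[\![\psi]\!]$.
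\end{thm}

Zhou's theorem applies because $Y$ is a complete intersection variety, smooth away from the origin.

\subsection{Pull-Backs and Residues}
\label{sec:residues}

A morphism of derived stacks is \emph{quasi-smooth} if its relative tangent complex is perfect of amplitude at most $1$. It then has a virtual pull-back on Chow groups. These pull-backs are functorial, and commute with proper push-forward and with each other in Cartesian diagrams \cite{Manolache,Khan}.

Let $\Cstar$ act on a separated Deligne--Mumford stack. After inverting $z$, an equivariant Borel--Moore class $\omega$ is the push-forward of a unique class on the fixed locus, its \emph{residue}. This is the usual localization theorem, applied to the coarse space. The residue along a fixed component depends only on an invariant open neighbourhood of that component. Push-forward along an invariant map which is proper on the fixed locus is defined by pushing forward the residue.

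Suppose that a fixed component lies in the zero locus $\Delta$ of an invariant section of a line bundle $\mathcal N$, and that $\mathcal N$ has non-zero weight there. The class $\Delta\cdot\omega$ on $\Delta$ pushes forward to $c_1(\mathcal N)\cap\omega$. So along that component
\begin{equation}
\label{eq:residue}
\operatorname{res}(\omega)=\operatorname{res}(\Delta\cdot\omega)/c_1(\mathcal N).
\end{equation}

\section{Light Points with Arbitrary Insertions}
\label{sec:light}

\subsection{The Moduli Stacks}

\begin{dfn}
For $r\in\{0,1,2\}$, let $\fB$ be the smooth Artin stack parametrizing:
\begin{itemize}
\item a genus-zero twisted curve $\mathcal C$ with $N$ markings $q_1,\dots,q_N$, called \emph{heavy};
\item a line bundle $\cL$ of degree $d+\sum_af_a$ such that $\mathcal C\to B\Cstar$ is representable;
\item a map $\varphi\colon\mathcal C\to(\PP^1)^r$ of degree $(1,\dots,1)$;
\item \emph{light} points $p_1,\dots,p_m$, which avoid the special points (nodes and heavy markings) but may coincide.
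\end{itemize}
Define $D(w)$ and $D^+(w)$ by \eqref{eq:divisors}, with $p_a$ in place of $t_a$, and put
\[
\cV=\bigoplus_i\cL^{w_i}(-D(w_i)),\qquad\cE=\bigoplus_j\cL^{d_j}(-D(d_j)).
\]
Define $\cV^+\subset\cV$ and $\cE^+\subset\cE$ in the same way using $D^+$. The stack $\cM^r_{N,\ff,d}$ parametrizes an object of $\fB$ together with a section $x$ of $\cV$ such that:
\begin{itemize}
\item $G(x)=0$, and $x$ is non-zero at generic points and special points;
\item each component on which $\varphi$ is constant has at least two special points, and if it has exactly two then it carries a light point or $\cL$ has positive degree on it.
\end{itemize}
\end{dfn}

\begin{lem}
$\cM^r_{N,\ff,d}$ is a proper Deligne--Mumford stack.
\end{lem}

\begin{proof}
Let $T=\Cstar\times(\Cstar)^m$, with basic characters $\chi,\eta_1,\dots,\eta_m$. Let it act on variables $x_i$ with weights $w_i\chi-\sum_a\lceil f_aw_i\rceil\eta_a$ and on variables $y_a$ with weights $\eta_a$. Put $\chi'=\chi-\sum_af_a\eta_a$, and take the rational character $\theta=\chi'+\sum_a\eta_a$. The weight of $x_i$ equals $w_i\chi'-\sum_a\langle-f_aw_i\rangle\eta_a$. Hence there are no non-constant invariants, and both the stable and semistable loci are $\{x\neq0,\ y_1\cdots y_m\ne0\}$.

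Add $r$ factors $\CC^2/\!/\Cstar$, each polarized by $\cO(A)$, and choose $A$ and $\varepsilon$ with $2/A<\varepsilon<1/(d+m+1)$. Consider $\varepsilon$-stable quasimaps having degree $d$ for $\chi'$, and degree one for each $\eta_a$ and each $\PP^1$. They have no base points in the factors $\PP^1$, and each $y_a$ cuts out one non-special point $p_a$. So they are exactly the objects in the definition, without the closed condition $G(x)=0$. Now apply Theorem~\ref{thm:CCK}.
\end{proof}

\subsection{The Basic Diagram}
\label{sec:diagram}

If each $x_i$ vanishes to order at least $f_aw_i$ at $p_a$, then a monomial of degree $d_j$ vanishes to order at least $f_ad_j$. The inequality is strict as soon as it is strict for one factor. These inequalities hold for the coefficients of the divisors \eqref{eq:divisors}, so they persist when points collide. Thus $G$ defines polynomial maps $\cV\to\cE$ and $\cV/\cV^+\to\cE/\cE^+$.

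Let $\pi$ be the universal curve over $\fB$. Restricting sections to the divisor $\sum_ap_a$ and then passing to quotients gives a commutative diagram of derived total spaces:
\[
\xymatrix{
R\pi_\star\cV\ar[r]^G\ar[d]&R\pi_\star\cE\ar[d]\\
\bA:=\pi_\star(\cV/\cV^+)\ar[r]^-G&\pi_\star(\cE/\cE^+).}
\]
The bottom row consists of vector bundles over $\fB$; let $Z\subset\bA$ be its derived zero locus. We give $\cM=\cM^r_{N,\ff,d}$ its derived structure as an open substack of the zero locus of the top row. The diagram induces $\rho\colon\cM\to Z$.

\begin{lem}
\label{lem:quasismooth}
The morphism $\rho$ is quasi-smooth.
\end{lem}

\begin{proof}
Its relative tangent complex is $R\pi_\star[\cV^+\xrightarrow{dG}\cE^+]$, with $\cV^+$ in degree zero. At a geometric point, the cohomology in degree two is $H^1(\mathcal C,\operatorname{coker}dG)$. The map $dG$ is onto away from the light points and the zeros of $x$. So its cokernel has finite support, and this group vanishes.
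\end{proof}

\subsection{The Interpolation Cycle}

Where the light points are distinct, the leading coefficient at $p_a$ is defined up to the action of $\Cstar$ on $V^{f_a}$. Indeed, rescaling the local co-ordinate by $\zeta$ acts on it as $\zeta^{\mp f_a}\in\Cstar$ does. So the definition of $\Gamma_\ff$ makes sense over $\fB$, and gives a reduced closed substack $\Gamma\subset Z\times X^\ff$. Let $\fB_0$ be the stack obtained from $\fB$ by forgetting the light points.

\begin{lem}
\label{lem:local}
The stack $\Gamma$ is flat over $\fB_0$, and flat over the part of $\fB$ where the light points are distinct. Over the open set where two complementary groups of light points are disjoint, $\Gamma$ is the fibre product of the corresponding stacks for the two groups.
\end{lem}

\begin{proof}
Fix a point of $\fB$ and a small smooth chart $B_0$ of $\fB_0$ at its image. Near the light points, choose a trivialization of $\cL$ and a function $t$ on the universal curve which is fibrewise \'etale and separates distinct light points. The functions $t(p_a)$ give an \'etale map from a chart of $\fB$ to $B_0\times\CC^m$. After shrinking this chart, $t$ identifies the divisors $D(w)$, $D^+(w)$ with those in \eqref{eq:divisors}. Closure commutes with smooth pull-back, so here $(\bA,\Gamma)$ is pulled back from $B_0\times(\bA_\ff,\Gamma_\ff)$. This gives flatness over $\fB_0$.

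Where two groups of the $t_a$ are disjoint, the Chinese remainder theorem writes $\bA_\ff$ as a product, compatibly with leading coefficients. So $\Gamma_\ff$ is a product there too. In particular it is the trivial family with fibre $\prod_a\Gamma^{f_a}$ where all $t_a$ are distinct.
\end{proof}

We define
\[
[\cM]=\rho^![\Gamma]\in A_\bullet(\cM\times X^\ff).
\]
A class in $H^\bullet(\cX^{f_a})=H^\bullet(X^{f_a})$ is inserted at $p_a$ by pulling it back from $X^\ff$. If $m=0$ then $\Gamma=Z=\fB$, and $[\cM]$ is the usual virtual class of quasimap theory.

The spaces of the Introduction are special cases, and this defines their pull-backs $\rho^!$. The stack $M_d$ is the fibre of $\cM^1_{0,\ff,d}$ over $(t_1,t_2,t_3)$. The stack $U_{\ff,d}$ is the locus in $\cM^1_{1,\ff,d}$ where $\mathcal C$ is irreducible and $\varphi(q_1)=\infty$, and $\ev$ lifts evaluation at $q_1$ followed by the involution of the inertia stack. By Lemma~\ref{lem:local}, the classes used there are the Gysin restrictions of $[\cM]$.

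\subsection{Splitting}

Let $\delta$ be a division into two parts of the heavy markings, the light points, the degree and the $r$ parametrizations. Let $\cM_1,\cM_2$ be the moduli stacks for the two parts, each with one additional heavy marking. By stability, at most one node of a given curve induces $\delta$. The smoothing parameter of the corresponding node of the coarse curve is a section of a line bundle on $\cM$. Let $\Delta_\delta$ be its zero locus. There the line bundle is the product of the two coarse tangent lines.

\begin{lem}
\label{lem:split}
Integrals and residues of $\Delta_\delta\cdot[\cM]$ are computed by $[\cM_1]\times[\cM_2]$, with $\sum_\epsilon\phi_\epsilon\otimes\phi^\epsilon$ inserted at the additional markings.
\end{lem}

\begin{proof}
Let $\fB_\delta$ parametrize objects of $\fB_1$ and $\fB_2$, together with a gluing of the additional markings and of the line bundles there. It is smooth over $\fB_1\times\fB_2$. It is also open and closed in the pull-back to $\fB$ of a boundary gluing map of $\fB_0$. By Lemma~\ref{lem:local}, the Gysin pull-back of $[\Gamma]$ to $Z\times_\fB\fB_\delta$ is the smooth pull-back of $[\Gamma_1\times\Gamma_2]$ from $Z_1\times Z_2$.

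Near the node, $x$ is a map to the smooth stack $\cX$. Gluing of maps therefore identifies the derived stacks
\[
\cM\times_\fB\fB_\delta=\cM_1\times_{\overline{I}\cX}\cM_2,
\]
where $\overline I\cX$ is the rigidified inertia stack. The map from this stack to $Z_1\times Z_2$ factors through $Z\times_\fB\fB_\delta$ and also through $\cM_1\times\cM_2$, in each case by quasi-smooth morphisms. By functoriality, the pull-back of $[\cM]$ along $\fB_\delta\to\fB$ equals the pull-back of $[\cM_1]\times[\cM_2]$ along the diagonal of $\overline I\cX$.

If the node has order $o$, then passing to the coarse smoothing parameter multiplies this class by $o$. And $o$ times the class of the diagonal of $\overline I\cX$ is the tensor dual to the pairing on the inertia stack, as in \cite[Section~6]{AGV}.
\end{proof}

\section{Calculation of the Big $J$-Function}
\label{sec:J}

\subsection{Localization on Graph Spaces}

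For $u,s\in H$, let $\langle\!\langle\cdots\rangle\!\rangle$ be the generating series of integrals over $[\cM^0_{N,\ff,d}]$ with the displayed insertions at heavy markings, with $s$ at $N'$ further heavy markings, and with $u$ at $m$ light points. Each integral is weighted by $Q^d/(m!\,N'!)$. Put
\[
S(z)\gamma=\gamma+\Big\langle\!\!\Big\langle\gamma,\frac{\phi_\epsilon}{z-\psi}\Big\rangle\!\!\Big\rangle\phi^\epsilon .
\]
Let $\Cstar$ act on $\PP^1$ with tangent weight $z$ at $0$. It then acts on $\cM^1_{N,\ff,d}$, and the class $[\cM^1_{N,\ff,d}]$ is equivariant. We say that a marked point $q$ is \emph{placed at} $0$ if we insert the equivariant class $\varphi(q)^\star[0]$, and similarly for $\infty$.

\begin{lem}
\label{lem:poly}
Let $\partial$ be a partial derivative in $u$ or in $s$, and let $\partial_{\alpha_a}$ be derivatives in $u$. The following are generating series of equivariant integrals over the stacks $\cM^1$, and hence are polynomial in $z$:
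\begin{enumerate}
\item $\big(S(z)\gamma,S(-z)\gamma'\big)$;
\item $\big(z\partial S(z)\gamma,S(-z)\gamma'\big)$;
\item $\big(z^k\partial_{\alpha_1}\cdots\partial_{\alpha_k}I(u,z),\,S(-z)\gamma'\big)\big|_{s=0}$, for $k\ge0$.
\end{enumerate}
In (3) the insertions are $\gamma'$ at one heavy marking placed at $\infty$, the classes $\alpha_a$ at light points placed at $0$, and $u$ at all other light points.
\end{lem}

\begin{proof}
At a fixed point, let $\mathcal C_0$ be the component on which $\varphi$ is non-constant. Its special points, its light points and the zeros of $x$ on it all lie over $0$ and $\infty$.

For (1), insert $\gamma$ and $\gamma'$ at heavy markings placed at $0$ and $\infty$, and insert $s$ and $u$ at the other points. At a contributing fixed point, both $0$ and $\infty$ are special points of $\mathcal C_0$. So $\mathcal C_0$ carries no light point and no zero of $x$, and by invariance it has degree zero. At each end of $\mathcal C_0$ there is either the distinguished marking itself or a node attaching an object of some $\cM^0$. In the second case the fixed component lies in a divisor $\Delta_\delta$, with normal class $z-\psi$ at $0$ or $-z-\psi$ at $\infty$.

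Apply \eqref{eq:residue} and Lemma~\ref{lem:split} at these nodes. The two ends contribute $S(z)\gamma$ and $S(-z)\gamma'$. What remains is the stack of two-pointed irreducible parametrized curves of degree zero, which is the product of the inertia stack with the space of positions of the two points. It contributes the Poincar\'e pairing divided by $z\cdot(-z)$. The classes $[0]$ and $[\infty]$ cancel this denominator, proving (1).

For (2), add one heavy or light point placed at $0$. It differentiates the contribution from that end and multiplies it by $z$.

For (3), note that by stability any subcurve attached to $\mathcal C_0$ contains a heavy marking. So nothing is attached at $0$. The end at $\infty$ contributes $S(-z)\gamma'$ as before. What remains, after capping with $[\infty]$, is the residue of $U_{\ff,d}$, with a factor $z$ for each of the $k$ distinguished points. By definition this is $z^k\partial_{\alpha_1}\cdots\partial_{\alpha_k}I$.
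\end{proof}

\subsection{Removing the Light Points}

Write $S=\mathrm{id}+S_1z^{-1}+\cdots$ and $\tau(u,s)=S_1\fun_0$.

\begin{pro}
\label{pro:rigid}
$S(z)=L_\cX(\tau(u,s),z)$.
\end{pro}

\begin{proof}
The series in Lemma~\ref{lem:poly}(1) is polynomial in $z$ and equals $(\gamma,\gamma')+O(z^{-1})$. Hence the adjoint of $S(-z)$ is $S(z)^{-1}$. By part (2), the operator $B_\partial=S^{-1}z\partial S$ is polynomial in $z$. It is also $\partial S_1+O(z^{-1})$, so
\[
z\partial S=SB_\partial,\qquad B_\partial=\partial S_1,\qquad B_\partial\fun_0=\partial\tau .
\]
For two partial derivatives we have $z^2\partial\partial'S=S(B_\partial B_{\partial'}+z\partial B_{\partial'})$. The left-hand side is symmetric, so all the operators $B_\partial$ commute. By linearity this remains true for arbitrary vector fields $\partial$ in $(u,s)$.

Let $\mathfrak m$ be the maximal ideal of $\Lambda[\![u,s]\!]$. Modulo $\mathfrak m$ we have $\tau=0$ and $\partial\tau/\partial s=\mathrm{id}$, since three-point invariants of degree zero define the Chen--Ruan product. So $(u,\tau)$ is a formal co-ordinate system over $\Lambda$, and the vectors $B_{\partial'}\fun_0$ span $H\otimes\Lambda[\![u,s]\!]$. Let $\partial$ be a derivative in $u$ with $\tau$ held fixed. Then $B_\partial\fun_0=0$, so
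\[
B_\partial B_{\partial'}\fun_0=B_{\partial'}B_\partial\fun_0=0
\]
for every $\partial'$. Thus $B_\partial=0$, and in these co-ordinates $S$ does not depend on $u$.

It remains to treat $u=0$. There $S$ consists of second derivatives of $\mathcal F^{0+}$ at $s$. Theorem~\ref{thm:Zhou} and the Dijkgraaf--Witten relation give $S=L_\cX(\sigma,z)$ for some $\sigma$. Applying both sides to $\fun_0$ and using \eqref{eq:qde}, we find $\sigma=\tau(0,s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:big}(1)]
Put $\tau(u)=\tau(u,0)$. Lemma~\ref{lem:poly}(3) with $k=0$ and Proposition~\ref{pro:rigid} show that
\begin{equation}
\label{eq:cone}
I(u,z)=L_\cX(\tau(u),z)\,v(u,z)
\end{equation}
with $v$ polynomial in $z$. By \eqref{eq:qde},
\begin{equation}
\label{eq:birkhoff}
z\partial_\alpha I=L_\cX(\tau(u),z)\big(\partial_\alpha\tau\bullet_\tau v+z\partial_\alpha v\big).
\end{equation}

For $d=0$ and $m=0$ we have $U_{\ff,0}=\cX$, which contributes $\fun_0$ to $I$. For $d=0$ and $m=1$ we have $U_{\ff,0}=\CC\times\cX^{f_1}$. Here $\cV^+$ and $\cE^+$ have no cohomology and $\rho$ is an open immersion, so $I_0(\alpha)=\alpha/z$. Therefore $v\equiv\fun_0$ and $z\partial_\alpha I\equiv\alpha$ modulo the maximal ideal.

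The Birkhoff factorization thus exists and is unique, and \eqref{eq:birkhoff} shows that $L=L_\cX(\tau(u),z)$. It also shows that $\partial_\alpha\tau\equiv\alpha$, so $\tau$ is invertible. Now apply \eqref{eq:qde}.
\end{proof}

\subsection{The Hypergeometric Terms}

\begin{proof}[Proof of Theorem~\ref{thm:big}(2)]
We have $\nu^+(d_j)\le d_j\sum_af_a+m$, so the hypothesis gives $\ell d_j>\nu^+(d_j)-1$. Hence $H^1(\cE^+)=0$. The vector bundle $H^0(\cE^+)$ consists of polynomials of degree at most $\ell d_j$ vanishing on $D^+(d_j)$. It splits as $E_{\rm top}\oplus E_{\rm low}$. The first summand records the coefficient of $t^{\ell d_j}$, for every $j$ with $\ell d_j\in\ZZ$. The second has weights $d_j\lambda-kz$ with $\nu^+(d_j)\le k<\ell d_j$.

Let $U'$ be the derived stack defined like $U_{\ff,d}$ but without the equations $G$. It has a quasi-smooth map $\rho'\colon U'\to\bA$ and an evaluation map $\ev'\colon U'\to\PP(V^\ell)$. By the basic diagram, $U_{\ff,d}$ is the derived zero locus of a section of $H^0(\cE^+)$ on $U'\times_\bA Z$. The component of this section in $E_{\rm top}$ is the pull-back by $\ev'$ of the equations of $\iota\colon\cX^{\langle\ell\rangle}\hookrightarrow\PP(V^\ell)$. Since $\bA$ is smooth, the push-forward of $\alpha\cap\rho'^{\,!}[\Gamma_\ff]$ to $U'$ is $R(\alpha;\lambda,z)\cap[U']^\vir$. It follows that
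\[
I_d(\alpha)=\iota^\star\ev'_\star\big(e(E_{\rm low})\,R(\alpha;\lambda,z)\cap[U']^\vir\big).
\]

On the fixed locus all $t_a$ vanish and $x_i$ is a multiple of $t^{\ell w_i}$, so $\lambda$ restricts to $P+\ell z$. Thus $e(E_{\rm low})$ becomes $\prod_j\Pi_{d_j}(\nu^+(d_j),\ell)$. The class $\ev'_\star[U']^\vir$ is a product of three factors:
\begin{itemize}
\item the inverse Euler class of the normal bundle to the fixed locus, whose weights are $z$ for each $t_a$ and $w_i\lambda-kz$ for $\nu(w_i)\le k<\ell w_i$;
\item the Euler class of the obstruction bundle $H^1(\cV)$, whose weights are $w_i\lambda-kz$ for $\ell w_i<k<\nu(w_i)$;
\item the class of the fixed locus as a co-ordinate subspace of $\PP(V^\ell)$, which has a factor $w_iP$ whenever $\ell w_i$ is an integer less than $\nu(w_i)$.
\end{itemize}
Their product is $z^{-m}/\prod_i\Pi_{w_i}(\nu(w_i),\ell)$.
\end{proof}

\section{The Quantum Cohomology Ring}
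\label{sec:ring}

We now prove Theorem~\ref{thm:ring}. We first evaluate the terms of $I$ with one light point, and then compare three light points with the quantum product.

\begin{lem}
\label{lem:one}
Let $f\in F$.
\begin{enumerate}
\item If $\alpha\in A^\bullet(\cX^f)$ is the class of a cycle, then $\alpha\cap[\Gamma^f]$ pushes forward to the class in $A^{\Cstar}_\bullet(Y^f)$ of the cone over that cycle. For $\alpha=P^h$ with $h\le\dim\cX^f$, this class is $\lambda^h\cap[Y^f]$.
\item If $\alpha$ is primitive, then $\alpha\cap[\Gamma^f]$ pushes forward to zero in $H^\bullet_{\Cstar}(V^f)$.
\item $z\partial_\alpha I|_{u=0}=\bI_0(\alpha)$ for all $\alpha\in H$, and $I(0,z)=\bI_0(\fun_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
The classes in (1) have positive dimension and agree away from the origin. The equivariant Chow groups of the origin vanish in positive dimension, so the classes are equal.

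The total space of $\cO_{\cX^f}(-1)$ maps properly and birationally to $\Gamma^f$. By localization, the push-forward in (2) is
\[
\prod_{i\colon fw_i\in\ZZ}(w_i\lambda)\cdot\int_{\cX^f}\frac{\alpha}{\lambda-P},
\]
which vanishes for primitive $\alpha$.

For $m=1$ we have $\Gamma_\ff=\CC\times\Gamma^f$, and the leading coefficient of $x_i$ has weight $w_i(\lambda-fz)$. So $R(\alpha)=0$ for primitive $\alpha$, and
\[
R(P^h\fun_f)=(\lambda-fz)^h\prod_{j\colon fd_j\in\ZZ}d_j(\lambda-fz).
\]
Theorem~\ref{thm:big}(2) now gives the terms of $\bI_0$ with $d>0$, and we have already seen that $I_0(\alpha)=\alpha/z$. For $m=0$ we have $R=1$, and the same formula gives $I(0,z)=\bI_0(\fun_0)$.
\end{proof}

It follows that $\tau(0)=\tau_0$. Write $\bullet=\bullet_{\tau_0}$, $\Theta(\alpha)=\partial_\alpha\tau|_{u=0}$ and $v_0=v(0,0)$. Equations \eqref{eq:cone} and \eqref{eq:birkhoff} give
\begin{equation}
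\label{eq:kappa}
\kappa(\alpha)=\Theta(\alpha)\bullet v_0,\qquad\kappa(\fun_0)=v_0 .
\end{equation}
As $v_0$ is invertible, $\Theta(\fun_0)=\fun_0$.

\begin{pro}
\label{pro:three}
$C(\alpha_1,\alpha_2,\alpha_3)=\big(\Theta\alpha_1\bullet\Theta\alpha_2\bullet v_0,\ \Theta\alpha_3\bullet v_0\big)$.
\end{pro}

\begin{proof}
Consider $\cM^2_{0,\ff,d}$ with three light points. The image of $\varphi=(\varphi_1,\varphi_2)$ defines a map to $\overline M_{0,0}(\PP^1\times\PP^1,(1,1))=\PP^3$. Integrate the product of
\[
(\alpha_1\times\alpha_2\times\alpha_3)\cdot\varphi_1(p_1)^\star[\pt]\cdot\varphi_1(p_2)^\star[\pt]\cdot\varphi_2(p_3)^\star[\pt]
\]
with the pull-back of the class of a point of $\PP^3$.

If this point represents a smooth curve, then by stability $\varphi$ is an isomorphism onto that curve. The fibre is $\cM^1_{0,\ff,d}$, and the integral is $C_d(\alpha_1,\alpha_2,\alpha_3)$.

Reducible curves form a quadric in $\PP^3$, which the position of the node identifies with $\PP^1\times\PP^1$. The pull-back of this quadric is the sum of the divisors $\Delta_\delta$ which separate the two parametrizations. This is because contracting a chain of rational curves multiplies the smoothing parameters of its nodes. Take the point on the quadric and apply Lemma~\ref{lem:split}. Each side of the node is an object of some $\cM^1$ with one heavy marking, whose position is fixed by a point class. Since $[\pt]^2=0$ on $\PP^1$, the only terms that survive have $p_1,p_2$ on the first side and $p_3$ on the second.

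After summing over degrees, the two sides are the values at $z=0$, $u=0$ of the series in Lemma~\ref{lem:poly}(3). Hence
\[
C(\alpha_1,\alpha_2,\alpha_3)=\big(L_\cX^{-1}z^2\partial_{\alpha_1}\partial_{\alpha_2}I,\ L_\cX^{-1}z\partial_{\alpha_3}I\big)\big|_{z=0,\,u=0}.
\]
Equation \eqref{eq:birkhoff} and its derivative identify the two entries with $\Theta\alpha_1\bullet\Theta\alpha_2\bullet v_0$ and $\Theta\alpha_3\bullet v_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
By Proposition~\ref{pro:three} and \eqref{eq:kappa}, the form $C(\alpha,\beta,\fun_0)=(\kappa\alpha,\kappa\beta)$ is non-degenerate. So $*$ exists and is unique, and the Proposition says that $\Theta(\alpha*\beta)=\Theta\alpha\bullet\Theta\beta$. Moreover
\[
\kappa(\alpha*\kappa^{-1}\fun_0)=\Theta\alpha\bullet\kappa(\kappa^{-1}\fun_0)=\Theta\alpha .
\]
This proves the first assertion. Setting $Q=0$ in the Proposition proves (3).

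We turn to (1). With the three light points fixed, $Z=[\prod_aY^{f_a}/\Cstar]$ is a complete intersection, so $\rho^![Z]=[M_d]^\vir$. By Lemma~\ref{lem:one}(1),
\[
C_d(\alpha_1,\alpha_2,\alpha_3)=\int_{[M_d]^\vir}P^{h_1+h_2+h_3}.
\]
The summands of $\cV$ and $\cE$ on $\PP^1$ have degrees $e(w_i)$ and $e(d_j)$, all at least $-2$. This gives the stated virtual dimension.

As a classical stack, $M_d$ is the zero locus of a section of $H^0(\cE)$ on the weighted projective space $\PP(H^0(\cV))$. Along $M_d$ the map $dG\colon H^1(\cV)\to H^1(\cE)$ is onto, by the argument of Lemma~\ref{lem:quasismooth}. So $M_d$ is empty if $b<0$, and otherwise the kernel $\mathcal K$ is a vector bundle of rank $b$. The tangent complex of the zero locus maps to that of $M_d$ with cone $\mathcal K[-1]$. By the excess intersection formula, $[M_d]^\vir$ is $c_b(\mathcal K)$ times the localized Euler class of $H^0(\cE)$. Finally
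\[
c(\mathcal K)=\frac{\prod_{i\colon e(w_i)=-2}(1+w_iP)}{\prod_{j\colon e(d_j)=-2}(1+d_jP)},
\]
and integration over $\PP(H^0(\cV))$ gives (1).

For (2), suppose that $d\cdot d_j>1$ for all $j$. The summands of $\cE^+$ have degree at least $d\cdot d_j-3>-2$, so $H^1(\cE^+)=0$. Let $M'$ be defined like $M_d$ but without the equations $G$. As in the proof of Theorem~\ref{thm:big}(2), $C_d$ is the integral over $[M']^\vir$ of $e(H^0(\cE^+))$ times the push-forwards to $V^{f_a}$ of the three classes $\alpha_a\cap[\Gamma^{f_a}]$. One of these vanishes by Lemma~\ref{lem:one}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
By \eqref{eq:I0}, the coefficient of $Q^d$ in $I(0,z)$ is $z^{k_{\langle d\rangle}+\lfloor d\rfloor k_\cX}\fun_{\langle d\rangle}$ times a polynomial in $P/z$. The hypotheses therefore give
\[
I(0,z)=a\fun_0+(a'\fun_0+a''P)z^{-1}+O(z^{-2})
\]
with $a,a',a''\in\Lambda$. By \eqref{eq:cone}, $v(0,z)=a\fun_0$ and $\tau_0=(a'\fun_0+a''P)/a$. By the string and divisor equations, $\bullet_{\tau_0}$ is obtained from $\bullet_0$ by the invertible substitution $Q\mapsto Qe^{a''/a}$. If $k_\cX<0$ then $a=1$ and $a''=0$. In that case $\Theta=\kappa$, and the last assertion is Proposition~\ref{pro:three}.
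\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Weighted Projective Space}

Let $c=0$. Each term of \eqref{eq:I0} with $d>0$ has at least $\dim\cX^f+1$ factors in its denominator. So $\kappa=\mathrm{id}$ and $\tau_0=0$, and $*$ is the small quantum product. Put
\[
|w|=\sum_iw_i,\qquad n_f=\sum_i\lceil fw_i\rceil,\qquad s_f=\prod_iw_i^{-\lceil fw_i\rceil}.
\]
Invert $Q$, and consider the algebra generated by $p$ subject to $p^{|w|}=s_1Q$. Give it the trace which sends $p^n$ to $1/\prod_iw_i$ and the other $p^k$, $0\le k<|w|$, to zero. By Theorem~\ref{thm:ring}(1), the linear isomorphism
\[
P^h\fun_f\longmapsto Q^{-f}s_f^{-1}p^{\,n_f+h}
\]
takes $C$ to the trace of the triple product. It is therefore an isomorphism of algebras. If $f'$ is the successor of $f$ in $F\cup\{1\}$, then $n_{f'}=n_f+\dim\cX^f+1$, and so
\[
P*\big(P^{\dim\cX^f}\fun_f\big)=Q^{f'-f}\,\frac{s_{f'}}{s_f}\,\fun_{\langle f'\rangle}.
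\]
This recovers \cite[Theorem~1.1 and Corollary~1.2]{CCLT}.

\subsection{A Non-Convex Calabi--Yau Threefold}

The hypersurface $X_7\subset\PP(1,1,1,1,3)$ does not satisfy the hypotheses of Corollary~\ref{cor:small}. Modulo $Q^{2/3}$, formula \eqref{eq:I0} gives
\[
\tau_0=0,\qquad\kappa\fun_0=\fun_0,\qquad\kappa P=P,\qquad\kappa\fun_{2/3}=\fun_{2/3}+15\,Q^{1/3}P .
\]
Theorem~\ref{thm:ring}(1) gives $C_{1/3}(\fun_{2/3},P,P)=7^3/3^2$, and $\int_\cX P^3=7/3$. Hence
\[
\langle\fun_{2/3},P,P\rangle_{0,3,1/3}=\tfrac{343}{9}-35=\tfrac{28}{9},
\]
that is, $\langle\fun_{2/3}\rangle_{0,1,1/3}=28$. This threefold is also treated in \cite{JSZ}.

\subsection{Three Primitive Classes}

Let $g_1,g_2,g_3\ge2$ be pairwise coprime, and put $g=g_1g_2g_3$. Choose integers $n_a$ with $2n_a>g_a$, and let $W_a=\CC^{2n_a}$ with all weights equal to $g/g_a$. Let $\cX\subset\PP(W_1\oplus W_2\oplus W_3)$ be the Fermat hypersurface of degree $g$. Then $k_\cX<0$, and every twisted sector has age at least $\min_a2n_a/g_a>1$. Since $k_f$ is $fk_\cX$ minus the age, Corollary~\ref{cor:small} applies.

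Define $f_a\in\frac1{g_a}\ZZ\cap[0,1)$ by $\langle-f_ag/g_a\rangle=1/g_a$. Then $V^{f_1}=W_2\oplus W_3$, and cyclically. The Fermat form on $W_a$ vanishes on the two complementary subspaces
\[
W_a^\pm=\{x_{2i}=\zeta_\pm x_{2i-1}\text{ for all }i\},
\]
where $\zeta_\pm$ are distinct $g_a$th roots of $-1$. Let
\[
\alpha_1=\sum_{\sigma,\sigma'=\pm}\sigma\sigma'\,\big[\PP(W_2^\sigma\oplus W_3^{\sigma'})\big]\in H^\bullet(\cX^{f_1}),
\]
and define $\alpha_2,\alpha_3$ cyclically. These classes are primitive, because the four cycles in each sum have the same degree.

\begin{pro}
$\displaystyle\langle\alpha_1,\alpha_2,\alpha_3\rangle^\cX_{0,3,1/g}=\frac8g\prod_{a=1}^3\big(1-(1-g_a)^{n_a}\big)$.
\end{pro}

\begin{proof}
Since $\kappa\alpha_a=\alpha_a$, the invariant equals $C_{1/g}(\alpha_1,\alpha_2,\alpha_3)$. For $d=1/g$ each $\ell g/g_a$ is an integer, so $\ell\in\ZZ$. We have $e(g/g_a)=0$ and $e(g)=1$. Thus $H^0(\cV)=\bigoplus_aW_a$, and $H^1(\cE^+)$ is the line bundle $\cO(g)$ on $M_d$.

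By Lemma~\ref{lem:one}(1) we must pull back products of linear subspaces. Each product selects two subspaces $W_a^\sigma$, $W_a^{\sigma'}$ of each $W_a$. Let $T_a$ be their intersection and $k_a=\dim T_a$. The pull-back is supported on the smooth stack $\PP(T_1\oplus T_2\oplus T_3)$. Its obstruction bundle is the kernel of the surjection
\[
\bigoplus_a\frac{W_a}{W_a^\sigma+W_a^{\sigma'}}\otimes\cO(g/g_a)\longrightarrow\cO(g),
\]
in which the $a$th quotient has dimension $k_a$. The integral of its Euler class is the coefficient of $y^{k_1+k_2+k_3-1}$ in
\[
\frac1{1+gy}\prod_a\Big(y+\frac{g_a}g\Big)^{k_a}.
\]
Dividing the product by $1+gy$ with remainder, we find that this coefficient is
\[
\frac1g\Big(1-\prod_a(1-g_a)^{k_a}\Big).
\]
Now $k_a=n_a$ if $\sigma=\sigma'$, and $k_a=0$ otherwise. Summing with signs gives the result.
\end{proof}

For instance, $(g_1,g_2,g_3)=(2,3,5)$ and $n_1=n_2=n_3=3$ give a terminal Fano hypersurface of degree $30$ on which three primitive classes have the invariant $312$ in degree $1/30$.

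\end{document}
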